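\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ham}[1]{\mathcal{X}_{#1}}
\newcommand{\DD}{\mathrm{d}}
\newcommand{\HF}{\mathrm{HF}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\reg}{\mathrm{reg}}

\begin{document}

\title[Obstructions to analytic integrable systems]{Symplectic obstructions to analytic integrable systems with arbitrary singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a Liouville manifold of dimension $2n$ which carries a real analytic integrable system with compact leaves. No assumption is made on the singularities. We prove that the symplectic homology of $X$ grows at most like a polynomial of degree $n$, which is sharp. Consequently, for $n\geq 8$ there are Stein manifolds diffeomorphic to $\R^{2n}$ which carry no such system. We also prove that if a leaf of an analytic integrable system, on any symplectic manifold, is a closed Lagrangian submanifold $Q$, then $\pi_1(Q)$ is virtually abelian and the homology of the loop space of $Q$ grows polynomially. This determines all such $Q$ for $n\leq 3$, and it removes convexity from the theorems of Kozlov and Taimanov. The proof combines an o-minimal count of orbits with Floer homology.
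\end{abstract}

\section{Introduction}

This paper is concerned with the existence problem for completely integrable Hamiltonian systems.

\begin{question}\label{q:main}
\emph{Suppose that hyperbolic and degenerate singularities of every kind are permitted.}
\begin{itemize}
\item[(1)] \emph{Which symplectic manifolds carry an integrable system with compact leaves?}
\item[(2)] \emph{Which Lagrangian submanifolds, besides tori, occur as leaves?}
\end{itemize}
\end{question}

Toric and semitoric systems are classified \cite{De88,PeVN09}, and they live on very special manifolds. Dullin and Pelayo \cite{DuPe16} showed how to create hyperbolic and degenerate singularities in a semitoric system. Once such singularities are allowed, every compact symplectic $4$-manifold with a Hamiltonian circle action carries an integrable system \cite{HoPa21}. If flat functions are allowed too, then so does every closed symplectic manifold \cite{Fo88}. The natural setting for Question~\ref{q:main} is therefore the real analytic one, to which the classical examples belong. See \cite{BMMT18} for related problems on degenerate leaves.

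Let $(M,\Omega)$ be a symplectic $2n$-manifold. We define the Hamiltonian vector field of $f$ by $\Omega(\ham{f},\cdot)=-\DD f$. An \emph{analytic integrable system} on $M$ is a map
$$F=(f_1,\ldots,f_n)\colon M\to\R^n$$
with Poisson commuting components, of rank $n$ on a dense set, such that $\Omega$ and $F$ are analytic for some real analytic structure on $M$. Its \emph{leaves} are the connected components of the fibers of $F$. They are compact if one of the $f_i$ is proper, as in the semitoric theory.

Our first result concerns part (1). The function $\rho_X(s)$ in it is the dimension of the part of the symplectic homology of $X$ which comes from Reeb orbits of period less than $s$. It is defined in Section~\ref{sec:floer}.

\begin{theorem}\label{thm:A}
If a Liouville manifold $X$ of dimension $2n$ carries an analytic integrable system with compact leaves, then there is a constant $C$ such that
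$$\rho_X(s)\leq C(1+s)^n .$$
In particular, for every $n\geq 8$ there is a finite type Stein manifold diffeomorphic to $\R^{2n}$ on which no analytic integrable system has compact leaves.
\end{theorem}

So the obstruction belongs to the symplectic form. It is not a property of a given Hamiltonian, and it cannot be read off from the smooth topology. Our second result concerns both parts of the question.

\begin{theorem}\label{thm:B}
Let $Q$ be a closed connected $n$-manifold. Assume one of the following.
\begin{itemize}
\item[(a)] $Q$ is a Lagrangian submanifold of a symplectic manifold $M$, and it is a leaf, possibly singular, of an analytic integrable system on $M$.
\item[(b)] Some open neighborhood of the zero section in $T^*Q$ carries an analytic integrable system with compact leaves.
\end{itemize}
Then $\pi_1(Q)$ has an abelian subgroup of finite index and of rank at most $n$. If $\pi_1(Q)$ is finite, then the universal cover of $Q$ is rationally elliptic.

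Conversely, if $n\leq 3$ and $\pi_1(Q)$ is virtually abelian, then $T^*Q$ carries a proper analytic integrable system which has the zero section as a leaf.
\end{theorem}

For instance, no analytic system on the cotangent bundle of a surface of genus two has compact leaves, and that surface is never a Lagrangian leaf, however degenerate the system is along it.

Let us compare this with earlier work. Kozlov \cite{Ko79} and Taimanov \cite{Ta87} proved that the configuration space of an analytically integrable geodesic flow has virtually abelian fundamental group. Butler \cite{Bu12} extended Kozlov's theorem to fiberwise convex Hamiltonians. These proofs use minimizing orbits, hence convexity. Paternain \cite{Pa92} related integrability to entropy and to rational ellipticity. Chen and Jiang \cite{ChJi26} and Liu, Liu and Zhang \cite{LLZ26} recently proved that analytic integrability forces zero topological entropy. That is a subexponential bound, and we need a polynomial one. Polynomial growth of Floer barcodes is known for analytic toric systems \cite{BaGi25}. Fomenko's theorem that Bott integrable energy levels are graph manifolds \cite{Fo87} restricts the topology of a hypersurface, so it does not exclude a circle bundle or a sphere. Finally, Theorem~\ref{thm:A} is the analogue for integrable systems of McLean's growth bound for affine varieties \cite{Mc12}.

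\begin{remark}
We do not settle Question~\ref{q:main}(1) for closed manifolds. On a closed manifold our results restrict the leaves of an analytic system, but they do not exclude its existence. See Question~\ref{q:closed}.
\end{remark}

\med\noindent
\emph{Structure of the paper.} Section~\ref{sec:tame} collects the tameness properties of analytic systems. Section~\ref{sec:floer} recalls Floer homology and gives a lower bound for the number of orbits of a Hamiltonian. In Section~\ref{sec:main} we state the general result, Theorem~\ref{thm:main}, and deduce the obstructions in Theorems~\ref{thm:A} and~\ref{thm:B}. We prove it in Section~\ref{sec:proof}. Section~\ref{sec:ext} contains two extensions, and Section~\ref{sec:ex} contains examples, including the converse in Theorem~\ref{thm:B}.

\section{Tameness of analytic integrable systems}\label{sec:tame}

Let $F$ be an analytic integrable system on $(U,\Omega)$. By Grauert's embedding theorem we may regard $U$ as a closed analytic submanifold of a Euclidean space $\R^m$. Write $\Phi^v$, $v\in\R^n$, for the time one map of $\sum v_i\ham{f_i}$.

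\subsection{Definable sets}

We say \emph{subanalytic} for globally subanalytic, and \emph{definable} for definable in the structure $\R_{\mathrm{an},\exp}$. This structure contains the subanalytic sets and is o-minimal \cite{DrMi94}. We use triangulation, cell decomposition, and the following three theorems.

\begin{itemize}
\item[(T1)] \emph{Uniform finiteness} \cite[Chapter 3]{Dr98}. The members of a definable family of sets have a uniformly bounded number of connected components. In particular a definable subset of $\Z^n$ is finite.
\item[(T2)] \emph{Hardt triviality} \cite[Chapter 9]{Dr98}. The image of a continuous subanalytic map can be partitioned into finitely many cells, over each of which the map is subanalytically homeomorphic to the projection of a product.
\item[(T3)] \emph{Parametric integration} \cite{CLR00,ClMi11}. Suppose that $g(x,t)$ is subanalytic and that $g(x,\cdot)$ is integrable for each $x$. Then $\int g(x,t)\,\DD t$ is a polynomial in subanalytic functions of $x$ and their logarithms. In particular it is definable.
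\end{itemize}

There are definable $C^\infty$ bump functions, built from $e^{-1/t}$.

\subsection{Saturated sets}

A set is \emph{saturated} if it is a union of leaves.

\begin{lemma}\label{lem:bump}
Let $L$ be a compact leaf and $W$ a neighborhood of $L$. There are a compact, saturated, subanalytic neighborhood $N_L\subset W$ of $L$ and a definable smooth function $\beta\geq 0$ on $\R^n$ with the following property. The function $b_L$ which equals $\beta\circ F$ on $N_L$ and $0$ elsewhere is smooth, and $b_L>1$ on $L$.
\end{lemma}

\begin{proof}
Let $c=F(L)$. The analytic set $F^{-1}(c)$ is locally connected, so $L$ is open in it. Hence there is an open subanalytic $O\supset L$, with compact closure in $W$, such that $\overline O\cap F^{-1}(c)=L$. Choose a closed ball $B$ centered at $c$ and disjoint from $F(\partial O)$, and put $N_L=\overline O\cap F^{-1}(B)$. A leaf which meets $N_L$ misses $\partial O$, so it lies in $N_L$. Take $\beta$ supported in the interior of $B$ with $\beta(c)>1$.
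\end{proof}

Now let $N\subset U$ be compact, saturated and subanalytic. The action $\Phi$ is defined for all times on $N$. It is analytic, so its restriction to $N\times\{|v|\leq \ell\}$ is subanalytic for each $\ell$.

Let $\Delta$ be the image under $F$ of the critical points in $N$, and put
$$N_\reg=N\setminus F^{-1}(\Delta).$$
The set $\Delta$ has measure zero by Sard's theorem, and $F$ is a submersion almost everywhere. Hence $N\setminus N_\reg$ has measure zero. By the Liouville--Arnold theorem each leaf in $N_\reg$ is an orbit of $\Phi$, and it is the quotient of $\R^n$ by a lattice of periods.

\begin{lemma}\label{lem:angles}
The set $N_\reg$ is a finite disjoint union of saturated subanalytic sets $E_j$, each of which is the product of a cell and a leaf. Moreover:
\begin{itemize}
\item[(i)] any point of $E_j$ can be joined inside $E_j$ to a fixed point $e_j\in E_j$ by a path of uniformly bounded length;
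\item[(ii)] there are definable maps $\tau\colon N_\reg\to\R^n$ and $A\colon N_\reg\to \mathrm{GL}(n,\R)$, with $A$ constant on leaves, such that for $x,y$ in the same leaf and $v\in\R^n$
\begin{equation}\label{eq:angles}
y=\Phi^v(x)\quad\Longleftrightarrow\quad \tau(x)+v-\tau(y)\in A(x)\,\Z^n .
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
Apply (T2) to $F|_{N_\reg}$, whose fibers are finite unions of leaves. We obtain the sets $E_j$ and subanalytic homeomorphisms $\Theta_j\colon C_j\times L_j\to E_j$ over cells $C_j\subset\R^n$, where $L_j$ is one leaf.

Triangulate $L_j$ and choose a base point in it. Choose $n$ subanalytic loops which form a basis of $\pi_1(L_j)\cong\Z^n$, and a subanalytic family of paths from the base point to all points of $L_j$. The family need not be continuous in the end point. Transport these data by $\Theta_j$. Every leaf in $N_\reg$ now has a base point $o$, a basis of loops at $o$, and paths from $o$ to all of its points, and these depend subanalytically on everything.

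For (i), combine these paths with a subanalytic family of paths in $C_j$. By (T1), each coordinate of each resulting path has a uniformly bounded number of intervals of monotonicity. Since $N$ is bounded, so are the lengths.

For (ii), let $V(x)$ be the $m\times n$ matrix with columns $\ham{f_i}(x)$, and put $\alpha=(V^tV)^{-1}V^t$. This is a subanalytic $\R^n$-valued one-form on $N_\reg$, and on each leaf it is dual to the frame $\ham{f_i}$. Thus a path $\sigma$ in a leaf from $x$ to $y$ satisfies $y=\Phi^{\int_\sigma\alpha}(x)$.

Let $\tau(x)$ be the integral of $\alpha$ over the chosen path from $o$ to $x$. Let the columns of $A(x)$ be the integrals over the $n$ loops. Then $x=\Phi^{\tau(x)}(o)$, and $A(x)\Z^n$ is the period lattice. This gives \eqref{eq:angles}.

Each of the paths is piecewise analytic and has finite length, and $\alpha$ is bounded on each leaf. So the integrands are integrable. They are subanalytic, and therefore $\tau$ and $A$ are definable by (T3).
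\end{proof}

We make no estimate of $\tau$ or $A$ near the singular leaves. This is why the type of the singularities plays no role below.

\section{Floer homology and growth}\label{sec:floer}

\subsection{Liouville manifolds}

A \emph{Liouville manifold} $(X,\lambda)$, with $\Omega=\DD\lambda$, is the completion of a compact Liouville domain with contact boundary $(Y,\lambda_Y)$. Outside a compact set, the \emph{skeleton}, it is $\bigl((0,\infty)\times Y,\ r\lambda_Y\bigr)$. We extend $r$ by zero on the skeleton. Finite type Stein manifolds are examples. So is $T^*Q$, with $r=|p|$ for a Riemannian metric on $Q$; its skeleton is the zero section.

We treat two cases at once.
\begin{itemize}
\item In the \emph{closed case}, an \emph{orbit} of a Hamiltonian $H\colon \R/\Z\times X\to\R$ is a one-periodic orbit, and $\Spec$ is the set of periods of closed Reeb orbits on $Y$. The coefficients are any field, with any choice of orientation data.
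\item In the \emph{open case}, $X=T^*Q$ and $q\neq q'$ are non-conjugate points of $Q$. An \emph{orbit} is a trajectory which goes in time one from $T_q^*Q$ to $T_{q'}^*Q$, and $\Spec$ is the set of lengths of geodesics from $q$ to $q'$. The coefficients are $\Z/2$.
\end{itemize}
In both cases $\Spec$ is closed, nowhere dense, and bounded away from zero.

The action of an orbit $x$ is $\int x^*\lambda-\int H_t(x(t))\,\DD t$. If $H=h(r)$, the nonconstant orbits lie where $|h'(r)|\in\Spec$, and an orbit at level $r$ has action
$$r h'(r)-h(r).$$

Call $H$ \emph{admissible of slope $s$} if $H=sr+\mathrm{const}$ near infinity, with $s>0$ and $s\notin\Spec$. If $a$ is not the action of an orbit, let $\HF^{>a}(H)$ be the homology of the Floer complex modulo the orbits of action less than $a$. A degenerate $H$ is first perturbed slightly. We use the following standard facts; see \cite{BPS03,Se08,CiOa18}.

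\begin{itemize}
\item[(F1)] If $H\leq H'$, there is a continuation map $\HF^{>a}(H)\to\HF^{>a}(H')$, and these maps are compatible with composition.
\item[(F2)] If all orbits of $H$ have action greater than $a$, then $\HF^{>a}(H)$ depends only on the slope $s$, and we write $\HF(s)$ for it. The continuation maps make the groups $\HF(s)$ into a direct system.
\item[(F3)] Suppose that $H\leq H'$ agree on $\{r\leq R'\}$ and equal $sr+\mathrm{const}$ near $\{r=R'\}$, where $s>0$ and $s\notin\Spec$. Suppose that for both of them the orbits of action greater than $a$ are exactly the orbits in $\{r<R'\}$. Then the continuation map is an isomorphism.
\end{itemize}
Fact (F3) holds because Floer and continuation trajectories with both ends in $\{r<R'\}$ stay there; see \cite[Lemma 7.2]{AbSe10} and \cite[Lemma 2.2]{CiOa18}. All groups and maps split according to the homotopy classes of the orbits.

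\begin{definition}
Let $\rho(s)$ be the rank of $\HF(s)\to\varinjlim_{s'}\HF(s')$. In the closed case the limit is the symplectic homology of $X$, and we write $\rho_X(s)$. The \emph{growth rate} of $X$ is $\limsup_{s\to\infty}\log\rho_X(s)/\log s$; see \cite{Se08,Mc12}.
\end{definition}

Let $\mathcal P_{q,q'}$ be the space of paths in $Q$ from $q$ to $q'$, and let $\mathcal P^{\leq s}_{q,q'}$ consist of the paths of length at most $s$. The action filtered isomorphism of Abbondandolo and Schwarz \cite{AbSc06}, applied to $|p|^2/2$, gives the following.
\begin{itemize}
\item[(F4)] In the open case $\varinjlim\HF(s)\cong H_*(\mathcal P_{q,q'};\Z/2)$, compatibly with homotopy classes. The image of $\HF(s)$ corresponds to the image of $H_*(\mathcal P^{\leq s}_{q,q'};\Z/2)$.
\end{itemize}

\subsection{A lower bound for the number of orbits}

The next statement is a counting version of the sandwich argument of Biran, Polterovich and Salamon \cite{BPS03} and Weber \cite{We06}. Compare \cite{MaSc11}, which treats starshaped hypersurfaces. No assumption is made on the level sets of $H$.

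\begin{proposition}\label{prop:sandwich}
Let $H$ be admissible with non-degenerate orbits. Assume that $H<0$ on the skeleton and $H\geq T$ on $\{r\geq R\}$, where $R>0$. If $0<s<T/R$ and $s\notin\Spec$, then $H$ has at least $\rho(s)$ orbits. The same holds in each homotopy class separately.
\end{proposition}

\begin{proof}
Choose $R<R''<R'$ with $sR'<T$. Choose $\kappa\in(0,s)$ such that $[s-\kappa,s]$ misses $\Spec$, and then $\eta\in(0,\kappa R)$. Let $c>0$ satisfy $-c\leq\min H$. We construct three Hamiltonians which depend only on $r$.

Let $G=r\,k(r)$, where $k'>0$, $k(r)=-c/r$ for $r\leq R$, and $k(r)=s-\eta/r$ for $r\geq R''$. Then $G$ is constant near the skeleton and admissible of slope $s$. Its orbits lie in $\{r<R''\}$, and their actions $r^2k'(r)$ are positive. On $\{r\leq R\}$ we have $G=-c\leq H$. On $\{R\leq r\leq R'\}$ we have $G<sR'<T\leq H$.

Choose $T'\in(sR',T)$. Since $H$ has positive slope, for small $\varepsilon>0$ we have $T'+\varepsilon r\leq H$ on $\{r\geq R\}$. We also require $\varepsilon<s$ and $\varepsilon<\inf\Spec$. The lines $sr-\eta$ and $T'+\varepsilon r$ cross at a point beyond $R'$. Let $H_-=h(r)$ equal $G$ for $r\leq R'$, and for $r\geq R'$ let it be the minimum of the two lines, smoothed at the corner from below so as to stay concave. Then $H_-\leq H$ and $H_-\leq G$.

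An orbit of $H_-$ in $\{r>R'\}$ has $h'(r)<s-\kappa$. The function $rh'-h$ equals $\eta$ at $R'$, and its derivative is $rh''\leq 0$. So the action of such an orbit is at most $\eta-R'\kappa<0$.

Finally, $H$ and $G$ are negative on the skeleton, which is compact. Hence there is a convex admissible function $H_+$ of $r$, of some slope $s_+>s$, which is a negative constant near the skeleton and satisfies $H_+\geq H$ and $H_+\geq G$. By convexity its orbits have positive action.

The actions for $G$, $H_-$ and $H_+$ are bounded away from zero. Choose $a$ close to zero and not an action of $H$. By (F1) and (F2) the two compositions
$$\HF^{>a}(H_-)\to\HF^{>a}(H)\to\HF(s_+),\qquad \HF^{>a}(H_-)\to\HF(s)\to\HF(s_+)$$
are equal. The second one passes through $G$, and its first arrow is an isomorphism by (F3). Hence it has rank at least $\rho(s)$, and so $\dim\HF^{>a}(H)\geq\rho(s)$.
\end{proof}

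\section{Main theorem}\label{sec:main}

The proof uses the integrable system only near one compact set.

\begin{definition}\label{def:around}
A Liouville manifold $X$ is \emph{integrable around its skeleton} if there are a relatively compact open neighborhood $V$ of the skeleton, an open set $U\supset\partial V$, and an analytic integrable system on $U$ whose leaves through $\partial V$ are compact.
\end{definition}

This holds if some neighborhood of the skeleton carries an analytic system with compact leaves. It also holds if a single compact energy level which encloses the skeleton has a neighborhood on which the Hamiltonian is one component of an analytic integrable system. The level need not be convex, starshaped or of contact type.

Fix $q_0\in Q$, and let $\rho^Q(s)$ be the rank of
$$H_*(\mathcal P^{\leq s}_{q_0,q_0};\Z/2)\to H_*(\mathcal P_{q_0,q_0};\Z/2).$$

\begin{theorem}\label{thm:main}
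Let $X$ be a Liouville manifold of dimension $2n$ which is integrable around its skeleton. Then there is a constant $C$ with the following properties.
\begin{enumerate}
\item[(1)] $\rho_X(s)\leq C(1+s)^n$.
\item[(2)] If $X=T^*Q$ with $Q$ closed and connected, then $\rho^Q(s)\leq C(1+s)^n$.
\item[(3)] If $X=T^*Q$ with $Q$ closed and connected, then there is a regular compact leaf $L\cong\mathbb T^n$ such that the image of $\pi_1(L)\to\pi_1(Q)$ has finite index.
\end{enumerate}
\end{theorem}

The proof is in Section~\ref{sec:proof}.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The estimate is part (1). For $n\geq8$, McLean \cite[Sections 1 and 2]{Mc11} associates with a finite group presentation a Stein domain diffeomorphic to the $2n$-ball, whose growth rate is infinite if the group is nontrivial. The completion of such a domain violates the estimate.
\end{proof}

\begin{proof}[Proof of the obstructions in Theorem~\ref{thm:B}]
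In case (a), identify a neighborhood of $Q$ in $M$ with a neighborhood $W$ of the zero section in $T^*Q$. By Lemma~\ref{lem:bump} there is a compact saturated neighborhood of $Q$ inside $W$. So Definition~\ref{def:around} holds for $T^*Q$, with $V$ a small disk bundle. In case (b) it holds as well.

The claim about $\pi_1(Q)$ follows from part (3).

Suppose that $\pi_1(Q)$ is finite, and let $\widetilde Q$ be the universal cover. The loop space of $\widetilde Q$ is a component of $\mathcal P_{q_0,q_0}$. By a theorem of Gromov \cite{Gr78}, each of its homology classes of degree $j$ comes from loops of length at most a constant times $j$. By part (2), the sum of its mod $2$ Betti numbers up to degree $j$ is $O(j^n)$. The same bound then holds for the rational Betti numbers. For a simply connected closed manifold, these sums grow exponentially unless the manifold is rationally elliptic \cite[Section 33]{FHT01}.
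\end{proof}

The converse in Theorem~\ref{thm:B} is proved in Section~\ref{sec:ex}.

\begin{question}\label{q:closed}
\emph{Is there a closed symplectic manifold which carries no analytic integrable system?}
\end{question}

Our method does not decide this. It needs a function of the integrals which separates a skeleton from infinity, and on a closed manifold a singular leaf may cross every candidate hypersurface.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We build from $F$ a function $K$ which vanishes near the skeleton and equals $1$ near infinity. Floer homology forces $TK$ to have many orbits, and tameness shows that it has at most $O(T^n)$. Below, $C$ denotes various constants which do not depend on $T$.

\smallskip
\noindent\emph{Step 1} (A cutoff which is a function of the integrals).
Apply Lemma~\ref{lem:bump} to the leaves through $\partial V$. By compactness, finitely many of the resulting functions $b_i$ have a sum $b$ which is greater than $1$ on $\partial V$. Here $b_i=\beta_i\circ F$ on $N_i$, and $b_i=0$ elsewhere. The set $N=\bigcup N_i$ is compact, saturated and subanalytic, and it contains $\partial V$.

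Let $\chi\colon\R\to[0,1]$ be smooth and definable, with $\chi(t)=1$ for $t\leq0$ and $\chi(t)=0$ for $t\geq1$. Define
$$K=0\ \text{ on }V,\qquad K=\chi\circ b\ \text{ on }X\setminus V.$$
This function is smooth because $\chi\circ b$ vanishes near $\partial V$. It is locally constant off $N$. Choose $R$ with $V\cup N\subset\{r<R\}$. Then $K=1$ on $\{r\geq R\}$.

On $N$ we have $\ham{K}=\sum_k\xi_k\ham{f_k}$, where
$$\xi=\mathbf 1_{X\setminus V}\;\chi'(b)\sum_i\mathbf 1_{N_i}\,(\nabla\beta_i)\circ F .$$
The map $\xi\colon N\to\R^n$ is bounded, and it vanishes where $b\geq 1$. The definable set $N\cap\{b<1\}$ is saturated, has finitely many components, and misses $\partial V$. So $\mathbf 1_{X\setminus V}$ is constant on each of these components. It follows that $\xi$ is definable and constant on leaves. Hence the flow of $K$ is
$$\varphi^T(x)=\Phi^{T\xi(x)}(x)\quad\text{for }x\in N,$$
and it is the identity off $N$.

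\smallskip
\noindent\emph{Step 2} (The volume of the graph).
We claim that the graph $\mathcal G_T=\{(x,\varphi^T(x)):x\in N\}$ satisfies
\begin{equation}\label{eq:vol}
\vol_{2n}(\mathcal G_T)\leq C(1+T)^n\qquad(T>0).
\end{equation}
Since $N$ is compact, we may measure volume in $\R^m\times\R^m$. Since $N\setminus N_\reg$ has measure zero, we may replace $\mathcal G_T$ by its part $\mathcal G_T^\reg$ over $N_\reg$.

Let $\tau$ and $A$ be as in Lemma~\ref{lem:angles}, and let $\ell=\sup|\xi|$. For $x\in N_\reg$ and $v\in\R^n$ put
$$w(x,v)=A(x)^{-1}\bigl(\tau(x)+v-\tau(\Phi^v(x))\bigr).$$
By \eqref{eq:angles} this lies in $\Z^n$. Since $A$ is constant on leaves,
$$w(x,v+v')=w(x,v)+w(\Phi^v(x),v').$$
The restriction of $w$ to $N_\reg\times\{|v|\leq\ell\}$ is definable. By (T1) it takes finitely many values, say of norm at most $w_0$. Dividing $T\xi(x)$ into $\lceil T\rceil$ equal parts, we obtain
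\begin{equation}\label{eq:wind}
|w(x,T\xi(x))|\leq w_0\lceil T\rceil .
\end{equation}

Let $P\subset\R^m\times\R^m$ be an affine subspace of codimension $2n$, and let $\mu\in\R^n$. Define $S(P,T,\mu)$ to be the set of $x\in N_\reg$ for which there is a point $y$ in the leaf of $x$ with
$$(x,y)\in P,\qquad \tau(x)+T\xi(x)-\tau(y)=A(x)\mu .$$
Two points are in the same leaf if and only if they lie in the same $E_j$ and have the same image under $F$. So the sets $S(P,T,\mu)$ form a definable family with \emph{real} parameters $(P,T,\mu)$; the flow for time $T$ does not appear in their definition. By (T1), each of them has at most $\nu$ components, where $\nu$ is independent of $(P,T,\mu)$.

If $\mu\in\Z^n$, then by \eqref{eq:angles}
$$S(P,T,\mu)=\{x\in N_\reg:\ (x,\varphi^T(x))\in P,\ w(x,T\xi(x))=\mu\}.$$
Suppose that $P\cap\mathcal G_T^\reg$ is finite. Then each of these sets is finite, so it has at most $\nu$ points. By \eqref{eq:wind},
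$$\#(P\cap\mathcal G^\reg_T)\leq\nu\,(2w_0\lceil T\rceil+1)^n .$$

By Crofton's formula, $\vol_{2n}(\mathcal G_T^\reg)$ is a constant times the integral of $\#(P\cap\mathcal G_T^\reg)$ over all $P$. This volume is finite for each $T$, so the intersection is finite for almost every $P$. The subspaces which meet $N\times N$ form a set of finite measure, which does not depend on $T$. This proves \eqref{eq:vol}.

\smallskip
\noindent\emph{Step 3} (Closed orbits).
We prove part (1). Let $\gamma(r)$ vanish for $r\leq R$, with $0<\gamma'\leq1$ for $r>R$ and $\gamma'=1$ for $r\geq R+1$. Fix $0<\varepsilon<\inf\Spec$, and put
\begin{equation}\label{eq:HT}
H^T=(T+2)K-1+\varepsilon\gamma(r).
\end{equation}
Let $\phi_t$ be its flow. Then $\phi_1=\varphi^{T+2}$ on $\{r\leq R\}$. On $\{r>R\}$ the map $\phi_1$ does not depend on $T$ and has no fixed points. By \eqref{eq:vol}, the graph $\mathcal G$ of $\phi_1$ over $\{r\leq R+1\}$ has volume at most $C(1+T)^n$.

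We perturb $H^T$ in a finite dimensional family and average, following the Crofton inequality of \cite{CGG24}. Choose smooth functions $g_1,\ldots,g_d$ supported in $\{r<R+3\}$, whose differentials span the cotangent space at each point of $\{r\leq R+2\}$. Let $\psi_u^t$ be the flow of $g_u=\sum u_ig_i$, where $u$ lies in a small closed ball $B\subset\R^d$. Let $\theta\colon[0,1]\to[0,1]$ be smooth, equal to $0$ near $0$ and to $1$ near $1$. The one-periodic Hamiltonian
$$H^{T,u}_t=H^T+\theta'(t)\,g_u\circ\phi_t^{-1}$$
is admissible, and its time one map is $\phi_1\circ\psi^1_u$.

We choose $B$ so small, independently of $T$, that the following hold:
\begin{itemize}
\item $|\theta'g_u|<1$;
\item all solutions of $\phi_1(y)=(\psi_u^1)^{-1}(y)$ lie in $\{r<R+1\}$;
\item the map $\Psi(y,u)=\bigl(y,(\psi^1_u)^{-1}(y)\bigr)$ is a submersion near $\{r\leq R+1\}\times B$.
\end{itemize}
By the first condition, $H^{T,u}<0$ on the skeleton and $H^{T,u}\geq T$ on $\{r\geq R\}$. By the second, the orbits of $H^{T,u}$ correspond to the points of $Z=\Psi^{-1}(\mathcal G)$ over $u$. By the third, $Z$ is a $d$-dimensional manifold and
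$$\vol_d(Z)\leq C\vol_{2n}(\mathcal G),$$
because $\Psi$ is a linear projection in finitely many fixed charts.

If $u$ is a regular value of the projection $Z\to B$, the orbits of $H^{T,u}$ are non-degenerate. By Sard's theorem and the area formula, there is a regular value with at most $C(1+T)^n$ preimages. Taking $T=sR+1$ in Proposition~\ref{prop:sandwich} gives part (1).

\smallskip
\noindent\emph{Step 4} (Chords).
Now let $X=T^*Q$, with projection $\pi$, and let $D$ be the diameter of $Q$. Use \eqref{eq:HT} with $\varepsilon=D/2$, and consider the open set
$$\mathcal W=\{(q,q'):\operatorname{dist}(q,q')>\varepsilon\}\subset Q\times Q .$$
For $(q,q')\in\mathcal W$ we have $\varepsilon<\inf\Spec$. So $H^T$ is admissible in the open case, and all of its orbits lie in $N$. They correspond to the preimages of $(q,q')$ under
$$\Pi_T\colon x\mapsto\bigl(\pi(x),\pi(\varphi^{T+2}(x))\bigr),$$
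and they are non-degenerate when $(q,q')$ is a regular value.

Almost every pair in $\mathcal W$ is non-conjugate and is a regular value. By the area formula and \eqref{eq:vol}, there is such a pair with at most $C(1+T)^n$ orbits. By Proposition~\ref{prop:sandwich} and (F4), this number bounds the rank of
$$H_*(\mathcal P^{\leq s}_{q,q'})\to H_*(\mathcal P_{q,q'})$$
for every $s<T/R$. Concatenation with minimal geodesics is a homotopy equivalence $\mathcal P_{q_0,q_0}\to\mathcal P_{q,q'}$ which increases lengths by at most $2D$. Hence $\rho^Q(s-2D)\leq C(1+T)^n$ for $s<T/R$. This proves part (2).

\smallskip
\noindent\emph{Step 5} (The fundamental group).
The argument with cosets is Taimanov's \cite{Ta87}. Floer homology supplies the orbits which he obtains from minimizing geodesics.

Each set $\Pi_T(N\setminus N_\reg)$ has measure zero. So we may fix a non-conjugate pair $(q,q')\in\mathcal W$ which, for every positive integer $T$, is a regular value of $\Pi_T$ and lies outside $\Pi_T(N\setminus N_\reg)$.

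Consider a homotopy class of paths from $q$ to $q'$. Its generator in $H_0(\mathcal P_{q,q'})$ comes from $\mathcal P^{\leq s}_{q,q'}$ for large $s$. By (F4) and Proposition~\ref{prop:sandwich}, the class contains the projection of an orbit $c$ of $H^T$ for some integer $T$. This orbit lies in one leaf of $N_\reg$, hence in one of the sets $E_j$.

Let $\sigma$ and $\sigma'$ be the paths of Lemma~\ref{lem:angles}(i) from $e_j$ to the initial and final points of $c$. Then
$$c\simeq\sigma^{-1}\cdot(\sigma\,c\,\sigma'^{-1})\cdot\sigma',$$
and the middle factor is a loop in $E_j$. The projection of $\sigma$ runs from $\pi(e_j)$ to $q$, and that of $\sigma'$ runs from $\pi(e_j)$ to $q'$. Their lengths are bounded independently of $c$. So they lie in finitely many homotopy classes.

Let $G_j$ be the image of $\pi_1(E_j,e_j)$ in $\pi_1(Q,\pi(e_j))$. We have shown that the set of homotopy classes of paths from $q$ to $q'$ is a finite union of sets $a\,G_j\,a'$. Composing with a fixed path from $q'$ to $q$, we see that $\pi_1(Q,q)$ is a finite union of cosets of conjugates of the groups $G_j$.

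By Neumann's lemma \cite{Ne54}, if a group is a finite union of cosets of subgroups, then one of these subgroups has finite index. So some $G_j$ has finite index. Since $E_j$ is the product of a cell and a leaf, $G_j$ is the image of the fundamental group of the leaf through $e_j$. This proves part (3) and completes the proof. \qed

\section{Extensions}\label{sec:ext}

Our first extension shows that the obstruction is present inside every symplectic manifold, including $\R^4$ and $\mathbb{CP}^2$.

\begin{theorem}
Every symplectic manifold $M$ of dimension $2n\geq4$ contains a closed Lagrangian submanifold $Q$ such that no analytic integrable system on $M\setminus Q$ has compact leaves.
\end{theorem}

\begin{proof}
The closed non-orientable surface of Euler characteristic $-4$ has a Lagrangian embedding in $\R^4$ \cite{Gi86}. Multiply it by a torus and scale it into a Darboux ball. This gives a Lagrangian $Q\subset M$ whose fundamental group is not virtually abelian. Identify a neighborhood of $Q$ with $\{|p|<2\delta\}\subset T^*Q$.

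Suppose that $M\setminus Q$ carries an analytic system with compact leaves. By Lemma~\ref{lem:bump}, the hypersurface $\{|p|=\delta\}$ lies in a compact saturated set $N'\subset M\setminus Q$. Choose $\delta'<\delta$ such that $V=\{|p|<\delta'\}$ has closure disjoint from $N'$. The leaves through $\partial V$ miss $N'$, so they stay in $U=\{0<|p|<\delta\}$. Thus $T^*Q$ is integrable around its skeleton. This contradicts Theorem~\ref{thm:main}(3).
\end{proof}

The second extension shows that periodic flows lower the exponent.

\begin{theorem}
Let $V$ be a relatively compact open neighborhood of the skeleton of a Liouville manifold $X$. Suppose that an analytic neighborhood of $\partial V$ carries a Hamiltonian action of $\R^k/\Z^k$ with analytic momentum map $J$, and that the components of the fibers of $J$ through $\partial V$ are compact. Then $\rho_X(s)\leq C(1+s)^k$.
\end{theorem}

\begin{proof}
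Carry out Lemma~\ref{lem:bump} and Step 1 with $J$ in place of $F$. Then $\varphi^T(x)=(T\xi(x))\cdot x$ on $N$, with $\xi\colon N\to\R^k$ bounded and definable. In Step 2, let $S(P,T,\mu)$ be the set of $x\in N$ for which there is $\vartheta\in[0,1)^k$ with
$$T\xi(x)-\vartheta=\mu,\qquad (x,\vartheta\cdot x)\in P .$$
This is a definable family, and only $O((1+T)^k)$ values $\mu\in\Z^k$ occur. So \eqref{eq:vol} holds with exponent $k$. Step 3 is unchanged.
\end{proof}

In particular, suppose that a Liouville $4$-manifold carries a semitoric or hyperbolic semitoric system $(J,H)$ in the sense of \cite{DuPe16}, with $J$ analytic. Then its growth rate is at most one, whatever the singularities of $H$.

\section{Examples}\label{sec:ex}

\subsection{Dimension at most three}

We prove the converse in Theorem~\ref{thm:B}. Let $n\leq3$ and let $\pi_1(Q)$ be virtually abelian. By the classification of surfaces and by geometrization (see \cite{AFW15}), $Q$ is flat, or spherical, or modelled on $S^2\times\R$. In each case we give a system $F$ which is polynomial in the momenta, is proper, and has the zero section as $F^{-1}(0)$.

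If $Q$ is flat, its holonomy group is finite. Take $n$ algebraically independent homogeneous invariant polynomials in $p\in\R^n$, the first of which is $|p|^2$. This works for every $n$.

On $T^*S^2$ let $\mathbf L\in\R^3$ be the angular momentum. The pair $(|\mathbf L|^2,L_3)$ is invariant under the antipodal map, so it gives a system for $S^2$ and for $\R P^2$.

The closed manifolds modelled on $S^2\times\R$ are diffeomorphic to quotients of $S^2\times\R$ by subgroups of $\{\pm1\}\times\mathrm{Isom}(\R)$. For these take $(|\mathbf L|^2,L_3,p_t^2)$, where $t$ is the coordinate on $\R$.

Finally let $Q=S^3/G$ with $G\subset \mathrm{SO}(4)$ finite. Let $\mathbf L,\mathbf R\colon T^*S^3\to\R^3$ be the momentum maps of left and right multiplication. The components of $\mathbf L$ commute with those of $\mathbf R$, the map $(\mathbf L,\mathbf R)$ has image $\{|\mathbf L|=|\mathbf R|\}$, and $|\mathbf L|$ is proportional to $|p|$. The group $G$ acts on $\mathbf L$ and $\mathbf R$ through finite rotation groups $G_1$ and $G_2$. Fix $e\neq0$ in $\R^3$ and put
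$$P_i(z)=\prod_{g\in G_i}\langle z,ge\rangle^2 .$$
Each $P_i$ is $G_i$-invariant and is not constant on spheres. So $\bigl(|p|^2,P_1(\mathbf L),P_2(\mathbf R)\bigr)$ is an integrable system on $T^*Q$. This completes the proof of Theorem~\ref{thm:B}.

\subsection{Higher dimensions}

An aspherical Lagrangian leaf has a torsion free, virtually abelian fundamental group, so it is homotopy equivalent to a flat manifold. By the construction above, every closed flat manifold is a leaf.

A simply connected Lagrangian leaf of dimension four is rationally elliptic, so it has $b_2\leq2$. Thus a K3 surface is never a Lagrangian leaf, and no analytic system on its cotangent bundle has compact leaves.

\subsection{Sharpness}

The system $(p_1,\ldots,p_n)$ on $T^*\mathbb T^n$ is proper. Both $\rho_X(s)$ and $\rho^Q(s)$ grow like $s^n$ in this case, so the exponent in Theorem~\ref{thm:main} cannot be lowered.

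Compactness of the leaves cannot be dropped. Any $n$ generically independent analytic functions on $Q$ pull back to an analytic integrable system on $T^*Q$.

Analyticity cannot be replaced by smoothness. Bolsinov and Taimanov \cite{BoTa00} constructed a smoothly integrable geodesic flow on a closed $3$-manifold $Q$ with Sol geometry, so $T^*Q$ carries a smooth system with compact leaves. Taimanov's theorem shows that no geodesic flow on this $Q$ is analytically integrable. Theorem~\ref{thm:B} shows that the symplectic manifold $T^*Q$ carries no analytic integrable system with compact leaves at all.

\end{document}
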